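\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Fast Evaluation of Automorphic $L$-functions]
{Fast Evaluation of Automorphic $L$-functions\\ on $GL(2)$ and $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The approximate functional equation evaluates an $L$-function of degree $n$ at
height $T$ in about $T^{n/2}$ steps. We show that the $L$-function of any cuspidal
automorphic representation of $GL(3)$ over $\Q$ can be evaluated on the critical line
in $O(T^{25/18+\varepsilon})$ steps. For $GL(2)$ the same algorithm takes
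$O(T^{2/3+\varepsilon})$ steps, which improves Vishe's exponent $7/8$. In both cases
it reads only the first $T^\varepsilon$ Dirichlet coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Riemann's hand computations of zeta zeros already rested on the fact that an
$L$-function can be evaluated by summing about as many terms as the square root of its
analytic conductor. For a fixed $L$-function of degree $n$ at height $T$, this means
$T^{n/2}$ terms; see \cite{rubinstein} for a survey. The cost can be shared among many
values computed together \cite{os,booker}. Whether a single value can be found more
quickly is a basic problem of computational number theory.

For the Riemann zeta function it can. Sch\"onhage \cite{schoenhage} lowered the
exponent from $1/2$ to $3/8$, Heath-Brown to $1/3$, and Hiary to $4/13$ (see
\cite{hiary}). Their methods use the explicit form of the coefficients, which turns
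short blocks of the sum into polynomial exponential sums. The coefficients of a cusp
form have no such structure. Nevertheless Vishe \cite{vishe} reached the exponent $7/8$
for holomorphic and Maass cusp forms on the upper half plane. He writes the $L$-value as
an integral over a long curve in $\G\backslash SL(2,\R)$, cuts the curve into segments,
and treats together those segments which lie close to each other modulo $\G$. To our
knowledge this is the best exponent known in degree two, and no exponent below $3/2$ has
been obtained for a general cusp form on $GL(3)$.

In this paper we obtain the exponent $25/18$ for every cuspidal automorphic
representation $\pi$ of $GL(3)$ over $\Q$, and the exponent $2/3$ for $GL(2)$. More
precisely, theorem~\ref{main} computes $L(\frac12+it,\pi)$ to within any fixed negative
power of $T=|t|+2$, in $O(T^{25/18+\varepsilon})$ and $O(T^{2/3+\varepsilon})$ bit
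operations respectively. There is no restriction on the level or the archimedean type.
The algorithm needs only the first $T^\varepsilon$ coefficients of the $L$-function,
rather than the first $T^{n/2}$.

We follow Vishe in cutting an orbit integral into pieces and reducing them modulo $\G$.
Our pieces are translates of one box in the maximal unipotent subgroup, weighted by one
nondegenerate character of frequency $R$. The integral over such a piece is itself an
automorphic function. Apart from an explicit phase, it varies slowly along the unipotent
subgroup, so it is determined by a table of about $R^2$ values for $GL(2)$, and $R^5$
values for $GL(3)$. The table can be built in nearly linear time, since the box is an
average of smaller copies of itself. The $L$-value is then a linear combination of about
$T/R$, respectively $T^{5/2}/R^4$, values of this function, and the two exponents come
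from balancing these costs. Interpolation from a precomputed table is a feature of
\cite{schoenhage}, and the interpolation of demodulated functions across a sequence of
scales is familiar from butterfly algorithms \cite{cdy}. The memory we use is of the
same order as the running time. We do not track the dependence on $\pi$, and we prove
nothing for $n\ge4$.

Section 2 selects a smooth vector in $\pi$ and shows how to evaluate it from the
Dirichlet coefficients. Section 3 constructs the tables. Section 4 uses them to compute
short additively twisted sums, and section 5 assembles the $L$-function from those sums.
An appendix collects the standard numerical facts used along the way.

\section{A Smooth Vector in a Cuspidal Representation}

In this section we fix notation and choose the automorphic function with which we shall
work. Let $n=2$ or $3$. Let $\pi$ be a unitary cuspidal automorphic representation of
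$GL(n)$ over $\Q$, of conductor $q$, with $L$-function
\[
L(s,\pi)\ =\ \sum_{m\ge1}\lambda(m)\,m^{-s}.
\]
The only bound on the coefficients that we need is $\lambda(m)\ll m$. We assume that the
central character is trivial on $\R_{>0}$; this normalization merely translates $s$.
Put $G=GL(n,\R)^+/\R_{>0}\simeq SL(n,\R)$, and let $\|g\|$ be the norm of the
representative of $g$ with determinant one. With $e_n=(0,\dots,0,1)$, set
\[
\G\ =\ \{\gamma\in SL(n,\Z)\mid e_n\gamma\equiv e_n \pmod q\}.
\]
We write $N$ for the group of unipotent upper triangular real matrices, with the entries
above the diagonal as coordinates, and $e(x)=e^{2\pi ix}$.

Throughout, $T$ is large. We fix a small number $0<\eta\le\frac1{100}$ and a large
integer $k$, both to be chosen in section 5, and put
\[
D\ =\ \lceil T^\eta\rceil .
\]
Implied constants may depend on $\pi$, $\eta$ and $k$, but \emph{exponents written as
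$O(1)$ are absolute}. An error is \emph{negligible} if it is $O(T^{O(1)}D^{-k})$. A
computation is \emph{cheap} if it takes $O(D^{O(1)})$ bit operations. The model of
computation is described in the appendix.

Fix $\beta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. We define a function
$K$ on $GL(n-1,\R)$ which vanishes on matrices of negative determinant. For $n=2$ let
$K(y)=y^{1/2}\beta(y)$. For $n=3$ let
\[
K\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}y_1y_2&0\\0&y_2\end{pmatrix}o\right)
\ =\ e(x)\,y_1\,\beta(y_1)\,\beta(y_2)\qquad(y_1,y_2>0,\ o\in SO(2)).
\]
The Kirillov model of an irreducible unitary generic representation of $GL(n,\R)$
contains every smooth function on $GL(n-1,\R)$ which transforms by the standard
character of the unipotent upper triangular subgroup, and has compact support modulo
that subgroup \cite[Proposition~5]{jacquet}. Hence $\pi_\infty$ has a smooth Whittaker
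function $W_\infty$ with $W_\infty(\diag(h,1))=K(h)$.

At the finite places we take the normalized newvector \cite{jpss}. Its Whittaker function
is given on $\diag(*,\dots,*,1)$ by Shintani's formula in the inverse roots of the Euler
factor; at ramified primes the missing roots are set equal to zero
\cite{matringe,miyauchi}. The product over all primes therefore equals
$\lambda(m)m^{-1/2}$ at $\diag(m,1)$ if $n=2$, and $A(m_1,m_2)/(m_1m_2)$ at
$\diag(m_1m_2,m_2,1)$ if $n=3$. Here $m,m_1,m_2$ are positive integers, the value is
zero at other positive rationals, and $A$ is the multiplicative function with
\begin{equation}\label{schur}
A(p^i,p^j)\ =\ \lambda(p^{i+j})\lambda(p^j)-\lambda(p^{i+j+1})\lambda(p^{j-1}),
\qquad \lambda(p^{-1})=0.
\end{equation}

Let $\phi$ be the restriction to $G$ of the smooth cusp form with these local components.
It is left $\G$-invariant. We use two standard facts about smooth cusp forms, for which
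we refer to \cite{cogdell}. The first is that $\phi$ and its derivatives under left
invariant differential operators are bounded, and that
\begin{equation}\label{decay}
\phi(\gamma g)\ \ll\ \|g\|^{-k}
\qquad\text{for $\gamma\in SL(n,\Z)$ and $g$ in a fixed Siegel set.}
\end{equation}
The second is the Whittaker expansion. Let
$p=\left(\begin{smallmatrix}h&b\\0&1\end{smallmatrix}\right)$, with $\det h>0$, be an
element of the mirabolic subgroup. For $n=2$ the expansion reads
\begin{equation}\label{exp2}
\phi(p)\ =\ h^{1/2}\sum_{m\ge1}\lambda(m)\,\beta(mh)\,e(mb),
\end{equation}
and for $n=3$,
\begin{equation}\label{exp3}
\phi(p)\ =\sum_{m_1,m_2\ge1}\ \sum_{(c,d)=1}\frac{A(m_1,m_2)}{m_1m_2}\,
e\bigl(m_2(cb_1+db_2)\bigr)\,K\bigl(\diag(m_1m_2,m_2)\,\gamma_{c,d}\,h\bigr),
\end{equation}
where $\gamma_{c,d}\in SL(2,\Z)$ has bottom row $(c,d)$. These are finite sums of
elementary terms. In (\ref{exp3}) a nonzero term has $m_2|(c,d)h|\asymp1$ and
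$m_1m_2^2\det h\asymp1$. Thus $\phi(p)$ is cheap to evaluate when $\|p\|\ll D^{O(1)}$.

We have no formula for $W_\infty$ away from the mirabolic subgroup. None is needed,
because the $\G$-translates of that subgroup contain grids fine enough for
interpolation.

\begin{prop}\label{evalphi}
For $\|g\|\le T^{O(1)}$, the value $\phi(g)$ can be computed cheaply with error
$O(D^{-k})$. Only the $\lambda(m)$ with $m\ll D^{O(1)}$ are used.
\end{prop}

\begin{proof}
By lattice reduction we find $\gamma_0\in SL(n,\Z)$ such that $\gamma_0g$ lies in a
fixed Siegel set. If $\|\gamma_0g\|>D$, we return $0$, as (\ref{decay}) permits.
Otherwise we use a fixed set of representatives for $\G\backslash SL(n,\Z)$ to replace
$g$ by a $\G$-translate with $\|g\|\ll D$.

Put $v=e_ng^{-1}$. Every nonzero real row vector has a $\G$-translate with positive last
coordinate, because $\G$ contains the elementary matrices $1+qE_{n1}$ and $1+E_{jn}$,
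$j<n$. By compactness of the sphere, a further translation from a fixed finite subset of
$\G$ achieves $v_n\gg|v|$. The vector $x=(v_1,\dots,v_{n-1})/v_n$ is then bounded.

Let $\bar u(x)$ be the identity matrix with its last row replaced by $(x,1)$. Then
$p=\bar u(x)g$ is a positive multiple of a mirabolic matrix, and $\|p\|\ll D$. The
function
\[
f(x')\ =\ \phi(\bar u(-x')p)
\]
satisfies $f(x)=\phi(g)$. Its derivatives of order $j$ are $O(D^{3j})$, since
$\|\Ad(p^{-1})\|\ll D^3$.

Choose a power $\ell\asymp D^4$ of $q+1$. Consider the grid of those $x'$ whose
coordinates all lie in $q\ell^{-1}(1+(q+1)\Z)$. By interpolation it suffices to evaluate
$f$ at $O(1)$ points of this grid near $x$. At such a point $\ell(x',1)$ is an integer
vector congruent to $e_n$ modulo $q$, and its first and last entries are coprime. The
Euclidean algorithm completes it to the last row of a matrix $\gamma\in\G$ with entries
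$O(\ell)$. Since $e_n\gamma\bar u(-x')=\ell e_n$, the matrix $\gamma\bar u(-x')p$ is a
positive multiple of a mirabolic matrix, and has norm $O(D^{O(1)})$. So
$f(x')=\phi(\gamma\bar u(-x')p)$ is given cheaply by (\ref{exp2}), or by (\ref{exp3})
and (\ref{schur}).
\end{proof}

\section{Localized Fourier Coefficients}

We now introduce the functions to be tabulated. For $u\in N$ let
$\chi(u)=\sum_iu_{i,i+1}$; this is a homomorphism from $N$ to $\R$. Put
$a(y)=\diag(y^{n-1},\dots,y,1)$, so that $\chi(a(y)ua(y)^{-1})=y\chi(u)$. Fix
$w_0\in C_c^\infty(\R)$ with
\begin{equation}\label{moments}
\int_\R w_0(x)\,dx=1,\qquad \int_\R x^jw_0(x)\,dx=0\quad(1\le j<k),
\end{equation}
and set $w(u)=\prod_{i<j}w_0(u_{ij})$. For $R\ge1$ we define
\begin{equation}\label{defF}
F_R(g)\ =\ \int_N\phi\bigl(g\,u\,a(1/R)\bigr)\,w(u)\,e(-R\chi(u))\,du .
\end{equation}
This function is left $\G$-invariant, and bounded uniformly in $R$. One may think of it
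as an abelian Fourier coefficient of the boundary values of $\pi$, as in \cite{voronoi},
taken in a window which $g$ moves around the flag variety. It is also a relative of the
localized vectors of \cite{nv}. We shall need only the definition.

Let $\mathfrak b$ be the Lie algebra of lower triangular matrices of trace zero. Its
dimension is
\[
\kappa=2\quad\text{for } n=2,\qquad\qquad \kappa=5\quad\text{for } n=3.
\]
The first lemma says that only these $\kappa$ directions have to be sampled finely.

\begin{lem}\label{smooth}
For $g_0\in G$, $\xi\in\mathfrak b$ and $\nu\in N$, put
\[
f(\xi,\nu)\ =\ e(-R\chi(\nu))\,F_R(g_0\exp(\xi)\,\nu).
\]
Then $\partial_\xi^{\sigma}\partial_\nu^{\tau}f\ll_{\sigma,\tau}R^{|\sigma|}$ for
$(\xi,\nu)$ in any fixed compact set, uniformly in $g_0$ and $R\ge1$.
\end{lem}

\begin{proof}
Write $F_R[\phi',w']$ for the integral (\ref{defF}) formed with $\phi'$ and $w'$ in place
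of $\phi$ and $w$. The substitution $u\mapsto\nu^{-1}u$ gives
\[
f(\xi,\nu)\ =\ F_R[\phi,w(\nu^{-1}\cdot)](g_0\exp\xi).
\]
Derivatives in $\nu$ act only on the weight, which stays in a bounded subset of
$C_c^\infty(N)$. Derivatives in $\xi$ are combinations, with smooth coefficients, of left
invariant derivatives $X\in\mathfrak{sl}(n,\R)$. So we must bound the effect of such an
$X$ on $F_R[\phi',w']$.

Expand $\Ad(u^{-1})X=\sum_YP_Y(u)\,Y$ in a basis of root vectors and diagonal matrices.
The $P_Y$ are polynomials. If $Y\in\mathfrak b$, then $\Ad(a(R))Y=R^{-i}Y$ with
$i\in\{0,1,2\}$, and the corresponding term of $XF_R[\phi',w']$ is
\[
R^{-i}F_R[Y\phi',P_Yw'].
\]
If $Y$ is tangent to $N$, integration by parts on $N$ shows that the term is
\[
-F_R[\phi',Y(P_Yw')]\ +\ 2\pi\sqrt{-1}\,R\,d\chi(Y)\,F_R[\phi',P_Yw'].
\]
Each derivative therefore produces finitely many integrals of the same kind, with
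coefficients $O(R)$. These integrals are bounded because all derivatives of $\phi$ are,
and the lemma follows by induction on $|\sigma|$.
\end{proof}

The second lemma lowers the frequency. Let $N_D$ be the set of $u\in N$ with coordinates
in $D^{-3}\Z$.

\begin{lem}\label{descent}
Uniformly for $g\in G$ and $R\ge D$,
\[
F_R(g)\ =\ D^{-3\dim N}\sum_{u\in N_D}w(u)\,e(-R\chi(u))\,
F_{R/D}\bigl(g\,u\,a(1/D)\bigr)\ +\ O(D^{-k}).
\]
For $1\le R<D$ the same holds with $\phi(gua(1/R))$ in place of $F_{R/D}(gua(1/D))$.
\end{lem}

\begin{proof}
If $R<D$, the derivatives of order $j$ of the integrand in (\ref{defF}) are $O(D^{2j})$.
The assertion is then the estimate for Riemann sums in the appendix.

Suppose $R\ge D$. Let $w_D$ be the multiple of $u\mapsto w(a(D)ua(1/D))$ with integral
one. A change of variables gives
\begin{equation}\label{inner}
e(-R\chi(u))\,F_{R/D}(gua(1/D))
=\int_N\phi(gu'a(1/R))\,w_D(u^{-1}u')\,e(-R\chi(u'))\,du' .
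\end{equation}
If we integrate this against $w(u)\,du$, we obtain (\ref{defF}) with the weight $w(u')$
replaced by
\[
\int_Nw(u'u_1^{-1})\,w_D(u_1)\,du_1 .
\]
The function $w_D$ has bounded $L^1$ norm, and on its support the coordinates of $u_1$
are $O(1/D)$. Expand $w(u'u_1^{-1})$ in these coordinates by Taylor's formula. By
(\ref{moments}) the nonconstant terms of degree less than $k$ integrate to zero. Hence the
new weight is $w(u')+O(D^{-k})$. It is supported in a fixed compact set, so the integral
of (\ref{inner}) against $w$ equals $F_R(g)+O(D^{-k})$.

Finally, for bounded $u$, the derivatives of order $j$ in $u$ of the right hand side of
(\ref{inner}) are $O(D^{2j})$, uniformly in $R$. We may therefore replace the integral
against $w$ by its Riemann sum of mesh $D^{-3}$.
\end{proof}

Applied repeatedly, this lemma alone would give no saving. The saving comes from reducing
modulo $\G$ after each step, so that the same values are requested many times.

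\begin{prop}\label{table}
Let $1\le R\le T$. The values of $F_R$ at any $J$ given points of norm $T^{O(1)}$ can be
computed, each with error $O(D^{-k})$, in $O\bigl((J+R^\kappa)D^{O(1)}\bigr)$ bit
operations. Only the $\lambda(m)$ with $m\ll D^{O(1)}$ are used.
\end{prop}

\begin{proof}
Let $\Delta$ be the set of diagonal matrices whose entries are integral powers of $2$,
the last entry being $1$. A Siegel set is contained in $\Delta C$ for some compact
$C\subset G$, since conjugation by its diagonal part keeps its unipotent part bounded.
The products $\exp(\xi)\nu$, with all coordinates of $\xi\in\mathfrak b$ and $\nu\in N$
less than $1$ in absolute value, form an open neighborhood $V$ of the identity. Cover $C$
by finitely many translates $c_iV$, and let $\gamma_j$ run through representatives of
$\G\backslash SL(n,\Z)$.

Call the elements $\gamma_j\delta c_i$, $\delta\in\Delta$, \emph{centers}. There are
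$O((\log T)^{n-1})$ centers of norm $T^{O(1)}$. Given $g$ of norm $T^{O(1)}$, lattice
reduction and Gaussian elimination cheaply produce a center $g_0$ and bounded $\xi,\nu$
such that
\begin{equation}\label{chart}
g\ \in\ \G\,g_0\exp(\xi)\,\nu,\qquad \|g_0\|\ll\|g\|.
\end{equation}

Consider the frequencies $R'=R,\ R/D,\ R/D^2,\dots$, ending with the first one less than
$D$. There are at most $1+1/\eta$ of them. A \emph{node} for $R'$ is a point
$g_0\exp(\xi)\nu$, where $g_0$ is a center, the coordinates of $\xi$ lie in
$(R'D)^{-1}\Z\cap[-2,2]$, and those of $\nu$ lie in $D^{-1}\Z\cap[-2,2]$. The number of
nodes for $R'$ of norm $T^{O(1)}$ is $O(R'^\kappa D^{O(1)})$.

We answer a request for $F_{R'}(g)$ as follows. First we find (\ref{chart}). By
lemma~\ref{smooth} and interpolation, $F_{R'}(g)$ is a linear combination, with bounded
coefficients, of the values of $F_{R'}$ at $O(1)$ nodes, up to an error $O(D^{-k})$. The
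first time the value at a node is needed, we compute it by lemma~\ref{descent} and store
it. This takes $O(D^9)$ requests for $F_{R'/D}$ if $R'\ge D$, and $O(D^9)$ applications
of proposition~\ref{evalphi} if $R'<D$.

Each descent multiplies norms by $O(D)$, so all points that occur have norm $T^{O(1)}$.
No node is computed twice. The total cost is therefore as stated. The coefficients in the
interpolation and in lemma~\ref{descent} have bounded absolute sum, so each descent
multiplies the existing error by $O(1)$ and adds $O(D^{-k})$. As the number of descents
is bounded, the final error is $O(D^{-k})$.
\end{proof}

\section{Short Additively Twisted Sums}

In this section we express sums of the $\lambda(m)$ over intervals of relative length
about $1/R$ in terms of $F_R$. Write $\widehat f(\xi)=\int_\R f(x)e(x\xi)\,dx$. For
$M>0$ and $\alpha\in\R$, put
\begin{equation}\label{defB}
B(M,\alpha)\ =\ \sum_{m\ge1}\lambda(m)\,\beta(m/M)\,
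\widehat w_0\bigl(R(m/M-1)\bigr)\,e(m\alpha).
\end{equation}
For $n=2$ this is a single value of $F_R$. For $n=3$ we must also remove the unwanted
terms of (\ref{exp3}), by an average over a two dimensional torus. The cost of that
average is governed by the Euclidean norm
\[
\|(i,l)\|_{M,\alpha}\ =\ \bigl|\bigl(R(i+\alpha l),\ R^2l/M\bigr)\bigr|
\]
on $\R^2$. Set $\mathcal N(M,\alpha)=1$ if $n=2$, and
\begin{equation}\label{defN}
\mathcal N(M,\alpha)\ =\ \#\{v\in\Z^2\mid\|v\|_{M,\alpha}\le2D\}\qquad\text{if } n=3.
\end{equation}

\begin{prop}\label{short}
Suppose $1\le R\le T$, and that $M$, $M^{-1}$ and $|\alpha|$ are at most $T^{O(1)}$. Up
to a negligible error, $B(M,\alpha)$ is a linear combination of at most
$\mathcal N(M,\alpha)$ values of $F_R$. Each point and each coefficient has size
$T^{O(1)}$ and can be computed cheaply.
\end{prop}

\begin{proof}
For $n=2$ take $g=\left(\begin{smallmatrix}R/M&\alpha\\0&1\end{smallmatrix}\right)$. Then
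\[
g\begin{pmatrix}1&x\\0&1\end{pmatrix}a(1/R)
\ =\ \begin{pmatrix}1/M&\alpha+Rx/M\\0&1\end{pmatrix},
\]
and (\ref{exp2}) gives $B(M,\alpha)=M^{1/2}F_R(g)$.

For $n=3$, let $u(x,y,z)\in N$ have entries $u_{12}=x$, $u_{23}=y$, $u_{13}=z$, and put
\[
g(y_0,z_0)\ =\ u(\alpha,y_0,z_0)\,\diag(R^2/M,\,R,\,1).
\]
Matrix multiplication gives
\begin{equation}\label{matrix}
g(y_0,z_0)\,u(x,y,z)\,a(1/R)\ =\
\begin{pmatrix}
1/M&\alpha+Rx/M&z_0+\alpha Ry+R^2z/M\\
0&1&y_0+Ry\\
0&0&1
\end{pmatrix}.
\end{equation}
Since $\G$ contains the integral points of $N$, there is a Fourier expansion
\[
\phi\begin{pmatrix}1/M&x&z\\0&1&y\\0&0&1\end{pmatrix}
\ =\ \sum_{(i,l)\in\Z^2}\phi_{i,l}(x)\,e\bigl((i+1)y+lz\bigr),
\qquad|\phi_{i,l}|\le\sup|\phi| .
\]
The coefficient $\phi_{0,0}$ comes from the terms of (\ref{exp3}) with $m_2=1$ and
$(c,d)=(0,1)$. Thus
\[
\phi_{0,0}(x)\ =\ M^{-1}\sum_{m\ge1}\lambda(m)\,\beta(m/M)\,e(mx).
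\]
We insert (\ref{matrix}) into (\ref{defF}) and integrate over $y$ and $z$:
\begin{multline}\label{alias}
e(-y_0)\,F_R(g(y_0,z_0))\ =\ \sum_{(i,l)\in\Z^2}e(iy_0+lz_0)\,
\widehat w_0\bigl(R(i+\alpha l)\bigr)\,\widehat w_0(R^2l/M)\\
\times\int_\R\phi_{i,l}(\alpha+Rx/M)\,w_0(x)\,e(-Rx)\,dx .
\end{multline}
The term $(i,l)=(0,0)$ equals $M^{-1}B(M,\alpha)$. The term indexed by $v\neq0$ is
$O(\|v\|_{M,\alpha}^{-k-2})$.

Let $v_1,v_2$ be a Gauss reduced basis of $\Z^2$ for the norm $\|\cdot\|_{M,\alpha}$.
Put $n_j=\lceil D/\|v_j\|_{M,\alpha}\rceil$ and
\[
\Lambda\ =\ \Z\,n_1v_1+\Z\,n_2v_2 .
\]
The angle between $v_1$ and $v_2$ lies between $60$ and $120$ degrees, so every nonzero
vector of $\Lambda$ has norm at least $\sqrt3D/2$. The vectors $j_1v_1+j_2v_2$ with
$0\le j_1<n_1$ and $0\le j_2<n_2$ have norm at most $2D$. Hence
$n_1n_2\le\mathcal N(M,\alpha)$.

Let $\Lambda^*\supset\Z^2$ be the dual lattice of $\Lambda$ under the standard pairing.
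Averaging (\ref{alias}) over $(y_0,z_0)\in\Lambda^*/\Z^2$ keeps exactly the terms with
$(i,l)\in\Lambda$. The nonzero ones contribute $O(D^{-k})$, because the points of
$\Lambda$ are $\sqrt3D/2$-separated. We conclude that
\[
B(M,\alpha)\ =\ \frac M{n_1n_2}\sum_{(y_0,z_0)\in\Lambda^*/\Z^2}
e(-y_0)\,F_R(g(y_0,z_0))\ +\ O(MD^{-k}).
\]
Representatives in $[0,1)^2$ are listed by means of the basis dual to $n_1v_1,n_2v_2$.
\end{proof}

\section{Evaluation of $L$-functions}

It remains to write an $L$-value in terms of the sums $B(M,\alpha)$, and to count the
values of $F_R$ that result. Let $s=\frac12+it$ and $T=|t|+2$, and assume
\[
2D\ <\ R\ \le\ T^{1/2}.
\]
The archimedean factor of $\pi$ has the form
\[
L_\infty(s)\ =\ \prod_{j=1}^n\pi^{-(s+\mu_j)/2}\,\Gamma\bigl(\tfrac{s+\mu_j}2\bigr),
\qquad\operatorname{Re}\mu_j>-\tfrac12 .
\]
Let $\omega$ be the root number. Since $\pi$ is unitary, the approximate functional
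equation \cite[Theorem~5.3]{ik} takes the form
\begin{equation}\label{afe}
L(s,\pi)\ =\ S+\omega\,q^{-it}\,\frac{\overline{L_\infty(s)}}{L_\infty(s)}\,\overline S,
\qquad S\ =\ \sum_{m\ge1}\lambda(m)\,U(m)\,m^{-it},
\end{equation}
where
\[
U(y)\ =\ \frac{y^{-1/2}}{2\pi i}\int_{\operatorname{Re}z=1}
\Bigl(\frac{\sqrt q}y\Bigr)^z\,\frac{L_\infty(s+z)}{L_\infty(s)}\,e^{z^2}\,\frac{dz}z .
\]
By Stirling's formula, the quotient of Gamma factors is
$O(T^{n\operatorname{Re}z/2}e^{O(|z|)})$ when $\operatorname{Re}z\ge0$ is bounded.
Moving the contour, we find for every fixed $\sigma>0$ and $j\ge0$ that
\begin{equation}\label{Ubound}
y^jU^{(j)}(y)\ \ll\ y^{-1/2}\,(T^{n/2}/y)^{\sigma}.
\end{equation}
Put $X=T^{n/2}D$. The terms of $S$ with $m\ge X/2$ have negligible absolute sum. For
$\frac14\le y\le2X$, the value $U(y)$ can be computed cheaply with negligible error: use
a Riemann sum of mesh $1/D$ over $|\operatorname{Im}z|\le D$. The required bounds on the
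derivatives of the integrand follow from Cauchy's estimates.

Fix a rational number $0<c_0\le\frac14$ such that $|\widehat w_0|\ge\frac12$ on
$[-2c_0,2c_0]$. For integers $r$ and $j$, put
\[
M_r=e^{c_0r/R},\qquad
\alpha_{r,j}=\frac1{M_r}\Bigl(\frac{jR}D-\frac t{2\pi}\Bigr),\qquad
I=\frac{D^2T}{R^2}.
\]
Let $\mathcal I$ be the set of pairs $(r,j)$ with $\frac12\le M_r\le X$ and $|j|\le I$.
There are $O(R\log T)$ values of $r$, so $\#\mathcal I\ll D^3T/R$.

\begin{lem}\label{packets}
There are coefficients $c_{r,j}\ll T^2$ such that, up to a negligible error,
\[
S\ =\ \sum_{(r,j)\in\mathcal I}c_{r,j}\,e(-M_r\alpha_{r,j})\,B(M_r,\alpha_{r,j}).
\]
They can all be computed, with negligible error, in $O(D^{O(1)}T/R)$ bit operations.
\end{lem}

\begin{proof}
Fix $\rho\in C_c^\infty(-1,1)$ with $\sum_{r\in\Z}\rho(x-r)=1$, and insert the partition
of unity $\rho_r(y)=\rho(c_0^{-1}R\log y-r)$ into $S$. On the support of $\rho_r$, the
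variable
\[
x\ =\ R(y/M_r-1)
\]
satisfies $|x|\le2c_0$, and $\beta(y/M_r)=1$. The pieces with $M_r<\frac12$ are empty.
Those with $M_r>X$ have negligible total.

For each remaining $r$, define a smooth function supported in $[-2c_0,2c_0]$ by
\[
h_r(x)\ =\ \frac{\rho_r(y)\,U(y)\,y^{-it}\,e^{itx/R}}{\widehat w_0(x)},
\qquad y=M_r(1+x/R).
\]
All derivatives of the phase $t(x/R-\log(1+x/R))$ are $O(T/R^2)$. Together with
(\ref{Ubound}) for $\sigma=1$, this gives $h_r^{(i)}\ll T^2(T/R^2)^i$. By Poisson
summation,
\[
\sum_{l\in\Z}h_r(x+lD)\ =\ \sum_{j\in\Z}c_{r,j}\,e(jx/D),
\qquad c_{r,j}=D^{-1}\widehat h_r(-j/D).
\]
The derivative bounds show that $c_{r,j}\ll T^2$ and
$\sum_{|j|>I}|c_{r,j}|\ll T^3D^{-k}$.

Multiply this identity by $\beta(y/M_r)\widehat w_0(x)e^{-itx/R}$. The term $l=0$
becomes $\rho_r(y)U(y)y^{-it}$. The terms $l\ne0$ have disjoint supports in
$|x|\ge D-1$, where $\widehat w_0(x)\ll D^{-k}$. Also
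$e(jx/D)e^{-itx/R}=e(\alpha_{r,j}(y-M_r))$. Therefore
\[
\rho_r(y)U(y)y^{-it}\ =\ \beta(y/M_r)\,\widehat w_0(x)
\sum_{|j|\le I}c_{r,j}\,e\bigl(\alpha_{r,j}(y-M_r)\bigr)\ +\ O(T^3D^{-k}),
\]
and the error vanishes for $y\ge4M_r$. Setting $y=m$, and summing against $\lambda(m)$
and over $r$, proves the formula.

To compute the $c_{r,j}$, sample the periodized function at $2^i$ equally spaced points,
where $4I\le2^i<8I$, and apply the fast Fourier transform. The aliasing error is bounded
by the tail estimated above. The cost is $O(ID^{O(1)})$ for each $r$.
\end{proof}

A single count $\mathcal N(M,\alpha)$ can be large when $\alpha$ is close to a fraction
with small denominator. The next lemma shows that this does no harm on average.

\begin{lem}\label{count}
For $n=3$,
\[
\sum_{(r,j)\in\mathcal I}\mathcal N(M_r,\alpha_{r,j})\ \ll\
D^{O(1)}\Bigl(\frac{T^{3/2}}R+\frac{T^{5/2}}{R^4}\Bigr).
\]
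\end{lem}

\begin{proof}
Fix $r$ and write $M=M_r$. By (\ref{defN}) it suffices to count the integer triples
$(i,l,j)$ with
\[
|j|\le I,\qquad|l|\le2DM/R^2,\qquad|i+\alpha_{r,j}\,l|\le2D/R<1.
\]
There are $O(I)$ triples with $l=0$.

Let $l\ne0$. As $j$ varies, $\alpha_{r,j}l$ moves in steps of $|l|R/(DM)$ through an
interval of length at most $2|l|DT/(RM)$. Thus $i$ takes $O(1+|l|DT/(RM))$ values. For
each of them, the number of possible $j$ is at most
\[
1+\frac{4D^2M}{|l|R^2}\ \ll\ \frac{D^2M}{|l|R^2}.
\]
Multiplying these bounds and summing over $l$, we obtain
\[
\sum_{|j|\le I}\mathcal N(M,\alpha_{r,j})\ \ll\
I+\frac{D^2M\log T}{R^2}+\frac{D^4TM}{R^5}.
\]
Now sum over the $O(R\log T)$ values of $r$, using $\sum_rM_r\ll RX$ and $X=T^{3/2}D$.
\end{proof}

\begin{thm}\label{main}
Let $n=2$ or $3$, and put
\[
\theta_2=\frac23,\qquad\theta_3=\frac{25}{18}.
\]
Let $\pi$ be a unitary cuspidal automorphic representation of $GL(n)$ over $\Q$, with
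central character trivial on $\R_{>0}$, and let $\varepsilon,A>0$. There is a
deterministic algorithm which, for real $t$ and $T=|t|+2$, computes $L(\frac12+it,\pi)$
with error $O(T^{-A})$ in $O(T^{\theta_n+\varepsilon})$ bit operations. Its input
consists of the conductor of $\pi$, and of approximations to $O(\log T)$ bits of $t$, the
$\mu_j$, the root number, and the $\lambda(m)$ with $m\le T^\varepsilon$. The implied
constants depend on $\pi$, $\varepsilon$ and $A$.
\end{thm}

\begin{proof}
We may assume that $T$ is large. By (\ref{afe}) it suffices to compute $S$.
Lemma~\ref{packets} and proposition~\ref{short} express $S$, up to a negligible error, as
a linear combination of at most
\[
J\ =\ \sum_{(r,j)\in\mathcal I}\mathcal N(M_r,\alpha_{r,j})
\]
values of $F_R$. The points and coefficients have size $T^{O(1)}$. By
proposition~\ref{table}, we therefore obtain $S$ with negligible error in
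\[
O\bigl((T/R+J+R^\kappa)\,D^{O(1)}\bigr)
\]
bit operations.

If $n=2$, then $J=\#\mathcal I\ll D^3T/R$ and $\kappa=2$. We take $R=T^{1/3}$, and the
cost is $O(T^{2/3}D^{O(1)})$.

If $n=3$, then $\kappa=5$ and $J$ is bounded by lemma~\ref{count}. We take $R=T^{5/18}$.
Then
\[
R^5=\frac{T^{5/2}}{R^4}=T^{25/18},\qquad\frac{T^{3/2}}R=T^{11/9},
\]
and the cost is $O(T^{25/18}D^{O(1)})$.

In both cases only the $\lambda(m)$ with $m\ll D^{O(1)}$ are read, and the total error is
$O(T^{O(1)}D^{-k})$. All exponents $O(1)$ are independent of $\eta$ and $k$. So we may
first choose $\eta$ small in terms of $\varepsilon$, and then $k$ large in terms of
$\eta$ and $A$.
\end{proof}

\appendix
\section{Numerical Tools}

We record here the elementary facts used above, in the form in which we need them.

\subsection{Interpolation}
Let $f$ be a smooth function of a bounded number of variables, with
$\partial^\sigma f\ll_\sigma\prod_is_i^{\sigma_i}$. Take a grid of spacing
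$\asymp1/(s_iD)$ in the $i$-th variable. Then Lagrange interpolation from the $k$ nearest
grid values in each variable recovers $f$ with error $O(D^{-k})$, and its coefficients
are $O(1)$. This follows by applying the usual remainder formula to one variable at a
time.

\subsection{Riemann sums}
Suppose that $f$ is a Schwartz function whose derivatives of order $j$ have $L^1$ norm
$O_j(Bs^j)$. Then its Riemann sum of mesh $1/(sD)$ differs from its integral by
$O(BD^{-k})$. Indeed, by Poisson summation the difference is the sum of the Fourier
transform over the nonzero points with coordinates in $sD\Z$, and integration by parts
bounds that sum.

\subsection{Lattice reduction}
Apply the algorithm of \cite{lll} to the rows of a rational approximation of $g$, taken
from the last to the first. In time polynomial in $\log(2+\|g\|)$, it gives
$\gamma_0\in SL(n,\Z)$ such that $\gamma_0g$ lies in a fixed Siegel set and
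$\|\gamma_0g\|\ll\|g\|$.

\subsection{Cutoff functions}
We build $\beta$ and $\rho$ from a smooth step function, defined in the usual way in terms
of $e^{-1/x}$. Let $w_*$ be the derivative of this step function. Then
\[
w_0(x)\ =\ \sum_{j=1}^k(-1)^{j-1}\binom kj\,j^{-1}\,w_*(x/j)
\]
satisfies (\ref{moments}). These functions are cheap to evaluate. So is $\widehat w_0$ on
bounded intervals, by a Riemann sum.

\subsection{Precision}
We count bit operations on a random access machine. Real numbers are carried to
$C\log T$ bits, with $C$ large in terms of $A$, $\eta$ and $k$. Arithmetic, the elementary
functions, and access to a stored value then cost a power of $\log T$. The same is true
of the Gamma quotients in section 5. Their arguments have imaginary part of size
$\asymp T$, so boundedly many terms of Stirling's series suffice.

The algorithm consists of a bounded number of stages. Each stage forms linear
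combinations of $T^{O(1)}$ terms with coefficients of size $T^{O(1)}$, or evaluates
functions whose first derivatives have size $T^{O(1)}$. Rounding errors therefore grow by
at most a fixed power of $T$, which the choice of $C$ absorbs. The discrete choices,
namely reduced bases, centers, interpolation nodes and the integers $n_1,n_2$, need to
satisfy their defining inequalities only up to constant factors. They can thus be made
from rounded data, at the cost of a constant factor in the estimates. The elements of
$\G$ are integer matrices and are computed exactly.

\end{document}
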